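\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{Validity of Prandtl expansions across a separation point\\ for the steady Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
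\maketitle

\begin{abstract}
We justify the Prandtl expansion for the steady two-dimensional Navier--Stokes equations on both sides of a point of boundary layer separation. Let a smooth solution of the Prandtl equation, driven by a potential flow, have a wall shear that changes sign transversally under an adverse pressure gradient. In a neighbourhood of this point independent of the viscosity $\nu$, we construct unforced Navier--Stokes flows with no slip on a wall at rest that follow the expansion up to $O(\sqrt\nu)$ in $L^\infty$. We also show that such Prandtl solutions exist on a flat plate. The resulting flows separate and contain a region of reversed flow. Earlier validity results required the velocity in the layer to keep one sign.
\end{abstract}

\section{Introduction and main result}

We study the small viscosity limit of the steady plane Navier--Stokes equations near a smooth wall $\Gamma$ at rest:
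\begin{equation}\label{NS}
v^\nu\cdot\nabla v^\nu-\nu\Delta v^\nu+\nabla q^\nu=0,\qquad \operatorname{div}v^\nu=0,\qquad v^\nu|_\Gamma=0 .
\end{equation}
According to Prandtl, $v^\nu$ should be close to an Euler flow $v^0$, except in a layer of thickness $\sqrt\nu$ governed by the Prandtl equation. One purpose of his theory was to explain separation: when the pressure rises along the wall, the wall shear can vanish, and beyond that point the fluid next to the wall moves backwards.

\medskip\noindent
At the level of the Prandtl equation much is known. As long as the velocity and the wall shear are positive, the equation is parabolic and Oleinik's theory applies \cite{OS}. Separation may come with the square root singularity of Goldstein \cite{Gol}, established in \cite{DM}; see \cite{DGIM} for other rates. It may also be \emph{regular}, the solution passing smoothly into the reversed region. Such solutions were computed by Catherall and Mangler \cite{CM}, who prescribed the displacement thickness instead of the pressure. They also appear in the formal theory of marginal separation \cite{Rub,SSK}. Where the flow is reversed the equation is of forward-backward type, and rigorous results are recent \cite{IM2,DMR}.

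\medskip\noindent
The link with \eqref{NS} has so far been established only for attached layers. After the work of Guo and Nguyen on moving walls \cite{GN}, G\'erard-Varet and Maekawa \cite{GVM} proved the Sobolev stability of shear layers on a wall at rest (see also \cite{CWZ}), and Guo and Iyer \cite{GI} treated layers such as the Blasius one on short intervals. Later results cover non-shear Euler flows and long intervals \cite{GZ1,GZ2}, the whole downstream region \cite{IM1}, convergent channels \cite{GX}, closed streamlines \cite{FGLT} and axisymmetric flows \cite{GLMZ}. In \cite{JT} the Euler flow changes direction, but far from the layers. In all these works the tangential velocity keeps one sign inside the layer, and on a wall at rest the wall shear does not vanish. The stability estimates depend on this in an essential way, and in \cite{GVM} these hypotheses are regarded as close to minimal, because they exclude reversed flow and separation. Separated solutions are known in slowly varying channels \cite{Fra}, but there viscosity acts across the whole section and there is no outer Euler flow.

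\medskip\noindent
We show here that the Prandtl expansion remains valid through a regular separation point. To our knowledge, this is the first justification of the expansion for a layer that separates.

\medskip\noindent
Let $v^0$ be a smooth potential flow, tangent to $\Gamma$ and nonzero near a point of $\Gamma$. We use its velocity potential $x$ and its stream function $y$ as conformal coordinates. Up to a reflection, the point is the origin and the fluid lies in $y>0$. Set
\[
W=|v^0|^2,\qquad \beta(x)=\pa_x\log W(x,0),\qquad \eps=\sqrt\nu,\qquad Y=y/\eps .
\]
The pressure gradient is adverse where $\beta<0$. In these variables the Prandtl problem for the stream function $\eps\Psi(x,Y)$ reads
\begin{equation}\label{Pr}
\Psi_Y\Psi_{xY}-\Psi_x\Psi_{YY}+\frac\beta2(\Psi_Y^2-1)=\Psi_{YYY},\qquad \Psi|_{Y=0}=\Psi_Y|_{Y=0}=0,\qquad \Psi_Y|_{Y=\infty}=1 .
\end{equation}
The usual form is recovered by taking $\int W^{-1/2}dx$ and $W^{-1/2}Y$, with $W=W(x,0)$, as variables. Let $\cS$ be the class of smooth functions of $(x,Y)$ all of whose derivatives decay faster than any power of $Y$. We consider a solution $\Psi^P$ of \eqref{Pr} for $x$ near $0$, write $U=\Psi^P_Y$ and $\tau(x)=U_Y(x,0)$, and assume
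\begin{gather}
U-1\in\cS,\qquad U(0,Y)>0\quad\text{for }Y>0,\label{A1}\\
\tau(0)=0,\qquad \tau'(0)<0,\qquad \beta(0)<0 .\label{A2}
\end{gather}
We then call the origin a \emph{regular separation point}. Let $\omega^\nu=\pa_2v^\nu_1-\pa_1v^\nu_2$; on the wall this is the shear.

\begin{theorem}\label{thm.main}
Assume \eqref{A1}--\eqref{A2}. There are positive numbers $L,y_0,\nu_0,C$ such that, for $0<\nu\le\nu_0$, system \eqref{NS} has a smooth solution in $\Omega=\{|x|<L,\ 0<y<y_0\}$, vanishing on $y=0$, with
\begin{equation}\label{est.main}
\Big\|v^\nu-U\Big(x,\frac y{\sqrt\nu}\Big)v^0\Big\|_{L^\infty(\Omega)}+\sup_{|x|<L}\big|\sqrt\nu\,\omega^\nu(x,0)-W(x,0)\tau(x)\big|\le C\sqrt\nu .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm.ex}
There exist a potential flow along a flat wall and a solution of \eqref{Pr} satisfying \eqref{A1}--\eqref{A2}.
\end{theorem}

\begin{remark}
By \eqref{Pr}, $U_{YY}(x,0)=-\beta/2>0$. So for small $x>0$ we have $U<0$ on an interval $0<Y<Y_c(x)$, with $Y_c(x)\sim4|\tau'(0)/\beta(0)|\,x$. By \eqref{est.main}, after reducing $L$, the wall shear of $v^\nu$ is positive for $x<-C\sqrt\nu$ and negative for $x>C\sqrt\nu$. Downstream there is a layer of thickness of order $\sqrt\nu$ in which the fluid moves backwards with speed of order one. Away from the wall, $v^\nu\to v^0$.
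\end{remark}

\begin{remark}
The wall, the Euler flow and the domain do not depend on $\nu$, and there is no force. No analyticity is assumed. As in \cite{GVM,GI}, the result is local in $x$. The values of $v^\nu$ on the three artificial sides of $\Omega$ come out of the construction, and we make no uniqueness claim. Singular separation of Goldstein type is not covered.
\end{remark}

\noindent
We now outline the proof. Its core is a right inverse, with polynomial loss in $\nu$, for the linearized equations (Theorem \ref{thm.lin}). There are two obstacles.

The first is the change of sign of $U$. The estimates of \cite{GI,GZ1,IM1} rest on the quotient $\phi/U$ of the stream function, which is now singular. The classical multiplier $\Delta\phi/U_{YY}$, used for instance in \cite{MW}, leaves a boundary term without sign. We use a combination of the two. For the model profile $U=\tau Y+Y^2/2$, the multiplier $\phi/Y-\frac Y2\Delta\phi$ annihilates the convection term for every constant $\tau$, and if $\phi=\phi_Y=0$ on the wall then
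\[
\iint\Delta^2\phi\,\Big(\frac\phi Y-\frac Y2\Delta\phi\Big)=\frac12\iint Y|\nabla\Delta\phi|^2+\iint Y\Big|\Delta\frac\phi Y\Big|^2 .
\]
All boundary terms cancel. Section \ref{sec.mult} extends this to profiles that are convex near the wall. In Section \ref{sec.Pr} we deduce that the linearized Prandtl equation is well posed when the displacement is prescribed, in line with \cite{CM}.

The second obstacle is behind Goldstein's singularity. By Prandtl's transposition, $A(x)U$ solves the linearized Prandtl equation for every $A$, with slip velocity $\tau A$ at the wall. To recover the displacement $A$ one must therefore divide by $\tau$. This loses a derivative, and the pressure $\eps|\pa_x|A$ returned by the outer flow cannot be treated as a perturbation at frequencies above $\nu^{-1/5}$, the scale found in \cite{Rub,SSK}. In Section \ref{sec.low} we show that this coupling has a good sign because $\tau'<0$. One scalar condition remains, and we meet it by adjusting the outer flow. This handles frequencies up to $\eps^{-0.66}$. Above $\eps^{-0.63}$ the outer flow is stiff enough to control the displacement (Section \ref{sec.high}).

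Theorem \ref{thm.main} is proved in Section \ref{sec.nl}, and Theorem \ref{thm.ex} in Section \ref{sec.ex}.

\section{Preliminaries}\label{sec.pre}

\subsection{Stream function}
From now on $\Delta=\pa_Y^2+\eps^2\pa_x^2$, and primes on $U$ denote $\pa_Y$. The stream function $\eps\Psi$ gives the velocity $\Psi_Yv^0-\eps\Psi_x(v^0)^\perp$ and the vorticity $\eps^{-1}Ww$, where $w=\Delta\Psi$. In a simply connected domain, the equations in \eqref{NS} are equivalent to
\begin{equation}\label{N}
\cN(\Psi):=W^{-1}\big(\Psi_Y(Ww)_x-\Psi_x(Ww)_Y-\Delta(Ww)\big)=0 .
\end{equation}
For $\eps=0$ this becomes the $Y$-derivative of \eqref{Pr},
\[
\cN_0(\Psi):=\Psi_Y(w_x+\beta w)-\Psi_xw_Y-w_{YY}=0,\qquad w=\Psi_{YY}.
\]
Its linearization at $\Psi^P$ is
\begin{equation}\label{LP}
\cL_P\phi=Uw_x-U''\phi_x-w_{YY}+c_1^0w+c_2^0w_Y+c_3^0\phi_Y,\qquad w=\phi_{YY},
\end{equation}
with $c_1^0=\beta U$, $c_2^0=-\Psi^P_x$, $c_3^0=U'_x+\beta U'$. The operator $\cN_0$ commutes with the shifts $Y\mapsto Y+A(x)$. Hence
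\begin{equation}\label{transp}
D\cN_0(\Psi)[A\Psi_Y]=A\,\pa_Y\cN_0(\Psi),\qquad\text{and in particular}\qquad \cL_P(AU)=0 .
\end{equation}

\subsection{Functional setting}
We only need to solve linear equations near $x=0$. We therefore make the coefficients periodic, with a small period $\ell$, and take \emph{antiperiodic} unknowns, $f(x+\ell)=-f(x)$. Their frequencies, the eigenvalues of $D=-i\pa_x$, satisfy $|k|\ge\pi/\ell$. We put $I=[-\ell/4,\ell/4]$.

Let $\la Y\ra=1+Y$, $\rho=\la Y\ra^4$ and $\varpi=(Y/\la Y\ra)^{1/2}$. For functions of $Y$ we set
\[
[f]=\|\rho f\|_{L^2(\R_+)},\qquad [f]_-=\sup\Big\{\Big|\int fz\rho^2\,dY\Big| :\ z\in C_c^\infty(0,\infty),\ [z]^2+[z']^2+[z'']^2\le1\Big\}.
\]
Then $[f]_-\le C[\varpi f]$ and $[f'']_-\le C[f]$. We write $\|f\|$ and $\|f\|_-$ for the $L^2(0,\ell)$ norms of $[f]$ and $[f]_-$. For a function of $x$ alone, $\|f\|$ is its $L^2(0,\ell)$ norm. We put $\|f\|_s=\|\pa_x^sf\|$ for $s\in\mathbb N$. The product $\la\cdot,\cdot\ra$ and the norm $\|\cdot\|_{L^2}$ carry no weight.

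Fix $c_0,C_0,Y_0>0$. A profile $U(Y)$ is \emph{admissible} if
\[
U(0)=0,\qquad U''\ge c_0\ \text{ on }[0,Y_0],\qquad U\ge c_0\ \text{ on }[Y_0/2,\infty),\qquad |\pa_Y^j(U-1)|\le C_0\la Y\ra^{-20}\quad(j\le6).
\]
Such a profile has at most one positive zero, which is simple. Real $\ell$-periodic coefficients $U,c_1,\dots,c_6$ are \emph{admissible} if each $U(x,\cdot)$ is admissible and, for $j\le6$,
\[
|\pa_Y^jU_x|+\ell|\pa_Y^jU_{xx}|+|c_3|+|c_5|+|c_6|\le C_0\la Y\ra^{-20},\qquad |c_1|+|c_2|+|c_4|\le C_0 .
\]
We also require $U-1,c_3,c_5,c_6\in\cS$, and that all derivatives of $c_1,c_2,c_4$ be bounded. We keep the notation $\tau=U'(x,0)$. Constants $c,C$ do not depend on $\ell$. Constants $c_s,C_s$ may depend on $s$, on $\ell$ and on higher derivatives of the coefficients. None depends on $\eps$, which is always taken small after $\ell$ has been fixed.

For $\alpha\ge0$ let $\cG_\alpha$ be the Dirichlet inverse of $\pa_Y^2-\alpha^2$ on $\R_+$. Its kernel is
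\begin{equation}\label{Green}
-\frac12\int_{|Y-Y'|}^{Y+Y'}e^{-\alpha t}\,dt=-\min(Y,Y')+\alpha YY'+O\big(\alpha^2(Y+Y')^3\big),
\end{equation}
and the $Y$-derivative of the remainder is $O(\alpha^2(Y+Y')^2)$. Put
\[
K_0=\eps^{-0.63},\qquad K_1=\eps^{-0.66}.
\]
We treat two settings together. In both, $\pa=im(D)$, where $m$ is real and $1$-Lipschitz, and $|m|\ge\pi/\ell$ on our frequencies.

\medskip\noindent
{\bf (P)} Here $\alpha=0$, and $m(k)=k$ or $m(k)=\max(-n,\min(k,n))$. The unknowns are $w(x,Y)$ and $p(x)$, with $\int_0^\infty Yw\,dY=0$. We set $\phi=\cG_0w-pY$ and $g=\phi_Y|_{Y=0}$. Note that $\cG_0w\to0$ as $Y\to\infty$. Thus the displacement is zero, $p$ is the pressure and $g$ is the slip.

\medskip\noindent
{\bf (H)} Here $m(k)=\max(k,K_0)$ and $\alpha=\eps m(D)$. The unknown is $w$, with $\int_0^\infty e^{-\alpha Y}w\,dY=0$. We set $\phi=\cG_\alpha w$ and $p=g=0$. Thus $\phi=\phi_Y=0$ on the wall.

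\medskip\noindent
In both cases, with $\Delta_\alpha=\pa_Y^2-\alpha^2$, we have $w=\Delta_\alpha\phi$, and we define
\begin{equation}\label{L}
\begin{gathered}
\cL\phi=\cR\,\pa\phi-\Delta_\alpha w+\cB\phi,\qquad \cR\phi=Uw-U''\phi,\\
\cB\phi=c_1w+c_2w_Y+c_3\phi_Y+ic_4\alpha w+ic_5\alpha\phi+c_6p,\\
X=\|w\|+\|p\|,\qquad \cD=\|\varpi w_Y\|+\|\varpi\alpha w\|,\qquad N=X+\cD .
\end{gathered}
\end{equation}
From the kernel of $\cG_\alpha$ we get, for every $Y$,
\begin{equation}\label{basic}
Y^{-1}\|\phi(\cdot,Y)\|+\|\phi_Y(\cdot,Y)\|+\|\alpha\phi(\cdot,Y)\|+\|\phi_{YY}\|_{L^2}\le CX,\qquad\text{so that}\qquad \|\varpi\cB\phi\|\le CN .
\end{equation}
Since $|\cG_\alpha w|\le C[w]$, an integration by parts also gives $\|\pa_Y\cG_\alpha w\|_{L^2}+\|\alpha\cG_\alpha w\|_{L^2}\le CX$.

For a periodic function $b(x)$, Young's inequality on the Fourier side gives
\begin{equation}\label{comm}
\|[\pa,b]f\|\le\sum_j|j||\hat b(j)|\,\|f\|\le C\big(\|b_x\|_{L^\infty}+\ell\|b_{xx}\|_{L^\infty}\big)\|f\| .
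\end{equation}
For real $b$, the same constant bounds $|\Re\la b\,\pa f,f\ra|/\|f\|^2$. In setting (H) we have
$|m(k+j)^3-m(k)^3|\le3|j|(1+|j|/K_0)\,m(k+j)m(k)$. Hence, for small $\eps$,
\begin{equation}\label{comm3}
|\Re\la\pa\alpha^2f,\tau f\ra|\le C\|\alpha f\|^2 .
\end{equation}

\subsection{Two interpolation inequalities}
In the next lemma all functions depend on $Y$ only.

\begin{lemma}\label{lem.Ehr}
Let $\eta>0$.

\noindent{\rm(1)} There is $C_\eta$ such that, for all admissible profiles $U$ and all $(w,p)$ as in {\rm(P)},
\[
[w]+|p|\le\eta[\varpi w']+C_\eta[Uw-U''\phi]_- .
\]
{\rm(2)} Let $U_0$ be admissible with $U_0'(0)=0$. There are $R$ and $C_\eta$ such that, if $\alpha>0$, $\int e^{-\alpha Y}w=0$ and $\phi=\cG_\alpha w$, then
\[
[w]\le\eta\big([\varpi w']+\alpha[\varpi w]\big)+C_\eta{\bf 1}_{\alpha\le R}\Big([U_0w-U_0''\phi]_-+\Big|\int_0^\infty e^{-\alpha Y}U_0'\phi\,dY\Big|\Big).
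\]
\end{lemma}

\begin{proof}
(1) If not, there are $U_n,w_n,p_n$ with $[w_n]+|p_n|=1$, $[\varpi w_n']\le1/\eta$ and $[U_nw_n-U_n''\phi_n]_-\to0$. Near the wall, $|w_n|\le C(1+|\log Y|)^{1/2}$. So, along a subsequence, $w_n$ converges in $L^2_{loc}[0,\infty)$, $\phi_n\to\phi$ in $C^1_{loc}$, $p_n\to p$ and $U_n\to U$, where $U$ obeys the same lower bounds.

In the limit, $U\phi'-U'\phi$ is constant, and it vanishes at $Y=0$. Thus $\phi$ is a multiple of $U$ on each interval where $U\ne0$. On the unbounded one $\phi+pY\to0$, so $p=0$ and $\phi=0$. If there is a second interval, $\phi=0$ there too, since $\phi$ is $C^1$ and the zero of $U$ is simple.

It follows that $[U_n''\phi_n]\to0$, and then $[\zeta w_n]_-\to0$ for any smooth cut-off $\zeta$ supported in $Y>Y_0$ and equal to $1$ near infinity. As $[(\zeta w_n)']$ is bounded, interpolation gives $[\zeta w_n]\to0$. Hence $[w_n]+|p_n|\to0$, a contradiction.

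(2) Hardy's inequality $\int_0^\delta|w|^2\le C\int_0^{2\delta}Y^2|w'|^2+C\int_\delta^{2\delta}|w|^2$, with $\delta=1/\alpha$, gives the claim for $\alpha>R=C\eta^{-2}$. For $\alpha\le R$ we argue as above, and it suffices to show that the limit $\phi$ vanishes. It satisfies, for some $\alpha\in[0,R]$,
\[
U_0(\phi''-\alpha^2\phi)=U_0''\phi,\qquad \phi(0)=\phi'(0)=0,\qquad \int e^{-\alpha Y}U_0'\phi=0 .
\]
Here $U_0>0$ for $Y>0$. Put $G=\phi/U_0$. If $\alpha=0$, then $G$ is constant and the last condition reads $G/2=0$. If $\alpha>0$, we multiply by $\bar G$ and get $\int U_0^2(|G'|^2+\alpha^2|G|^2)=0$. There is no boundary term, because $\phi=O(Y^{3/2})$ and $\phi'=O(Y^{1/2})$.
\end{proof}

\section{Linear result}\label{sec.lin}

Fix $y_0$ so that the coordinates are valid for $y\le2y_0$ and $x$ near $0$. In this region we consider a function
\begin{equation}\label{Psia}
\Psi^a=Y+\sum_{j=0}^{J+1}\eps^j\big(\psi_{j+1}(x,\eps Y)+\Phi_j(x,Y)\big),\qquad Y+\psi_1(x,0)+\Phi_0=\Psi^P,
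\end{equation}
where the $\psi_j(x,y)$ are smooth and harmonic, and $\Phi_j\in\cS$. Let $\cL^\eps=D\cN(\Psi^a)$ and $Q=(-L,L)\times(0,y_0/\eps)$, and set $\|\phi\|_{\mathcal X}=\|\phi\|_{H^4(Q)}+\|\rho\Delta\phi\|_{H^1(Q)}$.

\begin{theorem}\label{thm.lin}
Assume \eqref{A1}--\eqref{A2}. There are $L,C>0$ and, for all small $\eps$, a linear map $F\mapsto\phi$ such that
\[
\cL^\eps\phi=F\ \text{ in }Q,\qquad \phi|_{Y=0}=\phi_Y|_{Y=0}=0,\qquad \|\phi\|_{\mathcal X}\le C\eps^{-300}\|\rho F\|_{L^2(Q)} .
\]
\end{theorem}

\noindent
The value $300$ is irrelevant; what matters is that it does not depend on $\Psi^a$. The proof occupies Sections \ref{sec.mult}--\ref{sec.high}. We first put $\cL^\eps$ in the form \eqref{L}. With $w=\Delta\phi$ and $w^a=\Delta\Psi^a$,
\begin{equation}\label{Leps}
\cL^\eps\phi=Uw_x-U''\phi_x-\Delta w+c_1w+c_2w_Y+c_3\phi_Y+\eps c_4w_x+\eps c_5\phi_x,
\end{equation}
where $U$ is the Prandtl profile and
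\begin{gather*}
c_1=\frac{\Psi^a_YW_x-\Psi^a_xW_Y-\Delta W}W,\qquad c_2=-\Psi^a_x-\frac{2W_Y}W,\qquad c_3=\frac{(Ww^a)_x}W,\\
\eps c_4=\Psi^a_Y-U-\frac{2\eps^2W_x}W,\qquad \eps c_5=U''-\frac{(Ww^a)_Y}W .
\end{gather*}
Put $c_4^0=c_5^0=c_6=0$. We multiply each $c_i-c_i^0$ by a cut-off $\chi(y)$, equal to $1$ for $y\le y_0$ and to $0$ for $y\ge2y_0$. Then, in $U$, $c_i$ and $c_i^0$, we replace $x$ by $\ell\sigma(x/\ell)$, where $\sigma$ is a fixed smooth $1$-periodic function with $\sigma(t)=t$ for $|t|\le1/4$. With $L=\ell/4$, nothing changes in $Q$.

For small $\ell$ and $\eps$ the new coefficients are admissible, with constants independent of $\ell$ and $\eps$. Indeed $U''(0,0)>0$, and $U(0,Y)>0$ for $Y>0$. Moreover
\begin{equation}\label{cdiff}
c_i-c_i^0=O(\eps\la Y\ra)\quad(i=1,2),\qquad c_3-c_3^0=O(\eps)\ \text{ in }\cS,
\end{equation}
together with all derivatives.

\section{A multiplier for profiles with reversed flow}\label{sec.mult}

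In this section the coefficients are admissible and we are in either setting (P) or (H). We assume that $\cL\phi=F$, with $w$, $w_Y$, $w_{YY}$, $\pa w$, $\alpha^2w$, $p$ and $\pa p$ of finite norm.

\begin{proposition}\label{prop.Gar}
We have $c\,\cD^2\le\Re\la\pa p,g\ra+C\big(X^2+\|\varpi F\|^2\big)$.
\end{proposition}

\begin{proof}
Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[0,Y_0/2]$ and to $0$ on $[Y_0,\infty)$. Define
\[
a=\chi_0\,\frac{U/Y-\tau}{U''}+(1-\chi_0)\rho^2,\qquad b=-\frac{\tau+aU''}U,\qquad M=aw+b\phi+g .
\]
For $Y\le Y_0/2$ we have $b=-1/Y$, so $b$ is regular where $U$ changes sign. Since $U/Y-\tau=Y^{-1}\int_0^Y(Y-Y')U''dY'$,
\[
aU''+bU=-\tau,\qquad c\varpi^2\rho^2\le a\le C\varpi^2\rho^2,\qquad a(x,0)=0,\qquad a_Y(x,0)=\tfrac12 .
\]
Put $h=\phi/Y-g$, so that $M=aw-h$ near the wall. Hardy's inequality gives $\|h/Y\|_{L^2}\le C\|\phi_{YY}\|_{L^2}$. With \eqref{basic} we get $\|M/(\varpi\rho)\|_{L^2}\le CX$, and therefore
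\begin{equation}\label{G1}
|\la F-\cB\phi,M\ra|\le C\big(\|\varpi F\|+N\big)X .
\end{equation}

\noindent{\it Convection.} We expand $\Re\la U\pa w-U''\pa\phi,\,aw+b\phi\ra$. By \eqref{comm}, the terms $\Re\la aU\pa w,w\ra$ and $\Re\la bU''\pa\phi,\phi\ra$ are $O(X^2)$. In the term $-\Re\la aU''\pa\phi,w\ra$ we move $\pa$ onto $w$, again with an error $O(X^2)$. What remains is
\[
\Re\la\pa w,(bU+aU'')\phi\ra=-\Re\la\pa w,\tau\phi\ra .
\]
Put $\phi_\flat=\cG_\alpha w$. We may replace $\phi$ by $\phi_\flat$ here, because $\int Yw\,dY=0$ in setting (P). We obtain $\Re\la\pa\pa_Y\phi_\flat,\tau\pa_Y\phi_\flat\ra+\Re\la\pa\alpha^2\phi_\flat,\tau\phi_\flat\ra$, which is $O(X^2)$ by \eqref{comm} and \eqref{comm3}. Finally, in setting (P),
\[
\int_0^\infty\cR\,\pa\phi\,dY=\big[U\pa\phi_Y-U'\pa\phi\big]_0^\infty=-\pa p .
\]
Hence, in both settings,
\begin{equation}\label{G2}
\Re\la\cR\,\pa\phi,M\ra=-\Re\la\pa p,g\ra+O(X^2).
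\end{equation}

\noindent{\it Viscosity.} Let $\chi_1(Y)\ge0$ be smooth, supported in $[0,Y_0/2)$ and equal to $1$ near $0$. Write $M=aw-\chi_1h+M_1$. Then $M_1=b\phi+g+\chi_1h$ vanishes near the wall, and one integration by parts gives $\la\Delta_\alpha w,M_1\ra=O(NX)$. Put $w_0=w|_{Y=0}$. Integrating by parts, and using \eqref{comm} for $[\alpha,a]$, we find
\[
-\Re\la\Delta_\alpha w,aw\ra=\|\sqrt a\,w_Y\|_{L^2}^2+\|\sqrt a\,\alpha w\|_{L^2}^2-\tfrac14\|w_0\|^2+O(NX).
\]
Next, $w=Y\Delta_\alpha h+2h_Y$, with $h=0$ and $h_Y=w_0/2$ on the wall. By Green's formula,
\begin{align*}
\Re\la\Delta_\alpha w,\chi_1h\ra&=\tfrac12\|w_0\|^2+\Re\la w,\chi_1\Delta_\alpha h\ra+O(X^2)\\
&=\tfrac12\|w_0\|^2+\iint\chi_1Y|\Delta_\alpha h|^2+\iint\chi_1\,\pa_Y\big(|h_Y|^2-|\alpha h|^2\big)+O(X^2)\\
&\ge\tfrac14\|w_0\|^2-CX^2 .
\end{align*}
The boundary terms cancel, and so $-\Re\la\Delta_\alpha w,M\ra\ge c\,\cD^2-CNX$. We combine this with \eqref{G1} and \eqref{G2}, and apply Young's inequality.
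\end{proof}

To remove the term $X^2$ we use Lemma \ref{lem.Ehr} and the following two consequences of the equation. Let $\Pi^R$ be the projection onto the modes with $\alpha\le R$; it is the identity in setting (P). Put
\[
P=\int_0^\infty e^{-\alpha Y}\cR\phi\,dY,\qquad E=N+\|\varpi F\| .
\]
In setting (P) we have $P=-p$.

\begin{lemma}\label{lem.eq}
{\rm(1)} $\|\Pi^R\pa\,\cR\phi\|_-\le C(1+R^2)E$.

\noindent{\rm(2)} For $0<\delta<1$ we can write $P=P_1+P_2$, with $\|\pa P_1\|\le C\delta^{-1}E$ and $\|P_2\|\le C\delta^{3/2}E$.
\end{lemma}

\begin{proof}
We have $\pa\,\cR\phi=\Delta_\alpha w+F_1$, where $F_1=F-\cB\phi+[\pa,\cR]\phi$ satisfies $\|\varpi F_1\|\le CE$. This gives (1).

For (2), let $\zeta=0$ on $[0,\delta]$ and $\zeta=1$ on $[2\delta,\infty)$, with $|\zeta'|\le C/\delta$. Put $P_1=\int\zeta e^{-\alpha Y}\cR\phi\,dY$. Then
\[
\pa P_1=-\int_0^\infty\zeta'e^{-\alpha Y}(w_Y+\alpha w)\,dY+\int_0^\infty\zeta e^{-\alpha Y}F_1\,dY .
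\]
Both $\zeta'/\varpi$ and $\zeta/(\varpi\rho)$ are $O(\delta^{-1})$ in $L^2(\R_+)$, which gives the first bound. The second follows from $|\cR\phi|\le C(Y|w|+|\phi|)$ and \eqref{basic}.
\end{proof}

\section{Linearized Prandtl equation}\label{sec.Pr}

In this section we are in setting (P), with $m(k)=k$ unless stated otherwise. We write $X_s,\cD_s,N_s$ for the quantities $X,\cD,N$ associated with $\pa_x^s\phi$.

\begin{proposition}\label{prop.Pr}
Let $\ell$ be small, depending only on $c_0,C_0,Y_0$. Suppose that $\|F\|_s<\infty$ for all $s$, and prescribe either $p$ or $g$ as a smooth function. Then $\cL\phi=F$ has a unique solution with $N_s<\infty$ for all $s$. It satisfies
\begin{gather}
c_sN_s^2\le\Re\la\pa_x^{s+1}p,\pa_x^sg\ra+C_s\big(\|F\|_s^2+N_0^2\big),\label{Pr1}\\
N_s\le C_s\big(\|F\|_s+\min(\|p\|_{s+1},\|g\|_{s+1})\big).\label{Pr2}
\end{gather}
\end{proposition}

\begin{proof}
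{\it Step 1: the case $s=0$.} We allow the truncated symbol, with $n\ge\pi/\ell$. Lemma \ref{lem.eq}(1) gives $\|\cR\phi\|_-\le C\ell E$. By Lemma \ref{lem.Ehr}(1), applied for each $x$,
\[
X\le2\eta\cD+C_\eta\ell\,(X+\cD+\|F\|).
\]
We insert this in Proposition \ref{prop.Gar}, and choose first $\eta$ and then $\ell$ small. This gives $cN^2\le\Re\la\pa p,g\ra+C\|F\|^2$. Since $\|g\|\le CX$, we obtain \eqref{Pr2} for $s=0$, and uniqueness.

\smallskip\noindent{\it Step 2: tangential derivatives.} The function $\pa_x^s\phi$ solves the same equation with the source $F_s=\pa_x^sF+[\cL,\pa_x^s]\phi$. Since $|m(k)|\le|k|$,
\[
\|\varpi F_s\|\le\|F\|_s+C_s(X_s+N_{s-1}).
\]
Let $1\le K\le n$. We use Lemma \ref{lem.eq}(1) on the frequencies $|k|\ge K$. On the others we use $\cR\pa_x^s\phi=\pa_x(\cR\pa_x^{s-1}\phi)-[\pa_x,\cR]\pa_x^{s-1}\phi$. This gives
\[
\|\cR\pa_x^s\phi\|_-\le C_sK^{-1}(N_s+\|F\|_s)+CKN_{s-1}.
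\]
Lemma \ref{lem.Ehr}(1) holds for every $\eta$, with no further condition on $\ell$. Taking $K$ large, we get, for every $\eta>0$ and all large $n$,
\[
X_s\le\eta N_s+C_{s,\eta}(N_{s-1}+\|F\|_s).
\]
We insert this in Proposition \ref{prop.Gar}, applied to $\pa_x^s\phi$, and interpolate $N_{s-1}$ between $N_0$ and $N_s$. We obtain \eqref{Pr1}, with $\pa\pa_x^sp$ in place of $\pa_x^{s+1}p$, and then \eqref{Pr2}. The constants do not depend on $n$.

\smallskip\noindent{\it Step 3: existence.} For fixed $n$ the operator $\pa$ is bounded. The equation and Step 1 then also bound $\|w_Y\|+\|w_{YY}\|$. These bounds are uniform along the admissible family $tU+(1-t)U(0,\cdot)$, $tc_i$, for $0\le t\le1$. By the method of continuity it suffices to treat $t=0$, where the Fourier modes decouple.

For each mode, $-\pa_Y^2+imU$ is a compact perturbation of $-\pa_Y^2+im$, with $m\neq0$. It therefore has index $1$ from the weighted $H^2$ to the weighted $L^2$ space on $\R_+$. The term $U''\phi$ is compact. We add one unknown, $p$, and two conditions, namely $\int Yw=0$ and the value of $p$ or $g$. The index is then zero, and the a priori bound gives invertibility.

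The coefficients are smooth in $x$, so the inverse preserves regularity in $x$. We let $n\to\infty$ using Step 2.
\end{proof}

\begin{lemma}\label{lem.decay}
Let $\ell$ be small, and let $\varrho=e^Y$ or $\varrho=(j+Y)^j$ with $j\ge1$. Let $w$ be smooth and antiperiodic, with $\|w\|_s+\|w_{YY}\|_s<\infty$ for all $s$. Put $G=Uw_x+c_1w+c_2w_Y-w_{YY}$. Then
\[
\|\varrho\,\pa_x^sw\|_{L^2}\le C_{s,\varrho}\big(\|\varrho\,\pa_x^sG\|_{L^2}+\|w\|_s+\|\varpi w_Y\|_s\big).
\]
\end{lemma}

\begin{proof}
After a cut-off, whose commutator is bounded by the last two terms, we may assume that $w=0$ for $Y\le Y_0$. We truncate $\varrho$ to a bounded weight, keeping $|\varrho'|\le\varrho$. Testing with $\varrho^2w$ and with $\varrho^2w_x$, and using $U\ge c_0$, we get
\[
\|\varrho w_Y\|_{L^2}+\|\varrho w_x\|_{L^2}\le C\big(\|\varrho G\|_{L^2}+\|\varrho w\|_{L^2}\big).
\]
The last term is at most $C\ell\|\varrho w_x\|_{L^2}$ and is absorbed. The general case follows by induction: the commutators with $\pa_x^s$ are controlled by this estimate for $\pa_x^{s-1}w$.
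\end{proof}

The equation expresses normal derivatives in terms of tangential ones. So in Proposition \ref{prop.Pr} we have $w\in\cS$ whenever $F\in\cS$.

\begin{corollary}\label{cor.Pr}
{\rm(1)} There is a real trigonometric polynomial $p_0$ such that the solution with $F=0$ and $p=p_0$ has $g(0)\ne0$.

\noindent{\rm(2)} Take the periodized coefficients of $\cL_P$, and the corresponding $p_0$. For $F\in\cS$ and smooth $g_1$, both given for $x\in I$, there are $\kappa\in\R$ and a smooth $\phi$ such that, for $x\in I$,
\[
\cL_P\phi=F,\qquad \phi|_{Y=0}=0,\qquad \phi_Y|_{Y=0}=g_1,\qquad \phi_Y+\kappa p_0\in\cS .
\]
\end{corollary}

\begin{proof}
(1) Solve with $F=0$ and $g=\cos(\pi x/\ell)$. Approximate the resulting $p$ by a trigonometric polynomial, and use \eqref{Pr2}.

(2) Extend $F$ antiperiodically and solve with $p=\kappa p_0$. Choose $\kappa$ so that $g(0)=g_1(0)$. Then $A=(g_1-g)/\tau$ is smooth on $I$ by \eqref{A2}. Add $AU$ to the solution and use \eqref{transp}.
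\end{proof}

From now on $p_0$ is the polynomial in (2), and
\[
\psi^*(x,y)=-\sum_k\hat p_0(k)\,e^{ikx}\,\frac{\sinh ky}k .
\]
This function is harmonic, with $\psi^*=0$ and $\psi^*_y=-p_0$ on $y=0$.

\section{Analysis in low frequency}\label{sec.low}

In this section all functions are real and $s=400$. We denote by $\cL_0$ the operator of setting (P) with the coefficients $U,c_1,c_2,c_3$ of Section \ref{sec.lin}. Let $\Pi$ be the projection onto $|k|\le K_1$, and put
\[
\Lambda=\eps|D|,\qquad \tilde\Lambda=\eps|D|\,\vartheta(|D|/K_1).
\]
Here $\vartheta>0$ is smooth, equal to $1$ on $[0,1]$ and to a multiple of $t^{-4}$ for large $t$, with $-4\le t\vartheta'/\vartheta\le0$.

\subsection{Interaction with the outer flow}
Since $\tau'(0)<0$, we can choose a smooth $\theta(x)$ with
\[
\theta'>0,\qquad \theta(0)=0,\qquad \theta(x+\ell)=\theta(x)+\pi,\qquad \tan\theta=-\tau\ \text{ on }I .
\]
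To an antiperiodic $g$ we associate a periodic $B$ and an antiperiodic $A=A[g]$ by
\[
g=B\sin\theta+g(0)\cos\theta,\qquad A=B\cos\theta .
\]
Then $\|B\|_{H^{s-1}}+\|A\|_{s-1}\le C_s\|g\|_s$. If $g(0)=0$, then $\tau A+g=0$ on $I$.

\begin{lemma}\label{lem.sign}
We have $\la\pa_x^{s+1}\tilde\Lambda A,\pa_x^sg\ra\le-c_s\|\tilde\Lambda^{1/2}A\|_s^2+C_s\eps K_1\|g\|_s^2$.
\end{lemma}

\begin{proof}
Let $\mu(k)=\eps k^{2s+1}|k|\,\vartheta(|k|/K_1)$, which is odd and increasing. The left side equals $\la i\mu(D)A,g\ra$. The term $g(0)\cos\theta$ contributes at most $C_s\eps\|g\|_s^2$. Since $\la\mu(D)f,f\ra=0$ for real $f$, the remaining part is
\[
\la i\mu(D)(B\cos\theta),B\sin\theta\ra=-\tfrac12\la e^{-i\theta}\mu(D)e^{i\theta}B,B\ra .
\]
Put $\lambda(k)=\mu'(k)^{1/2}+\eps^{1/2}$ and $\la k\ra=1+|k|$. Uniformly in $\eps$, $\lambda^2$ is comparable to $\eps\la k\ra^{2s+1}\vartheta(|k|/K_1)$, and
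\[
|\mu''|\le C_s\lambda^2/\la k\ra,\qquad |\lambda'|\le C_s\lambda/\la k\ra,\qquad \lambda(k+j)\le C_s\la j\ra^{s+1}\lambda(k).
\]
The Fourier coefficients of $e^{i\theta}$ decay rapidly. We expand $\mu(k+j)=\mu(k)+j\mu'(k)+\cdots$ by Taylor's formula, and then commute $\mu'(D)^{1/2}$ with $\theta'$. Using $\la\mu(D)B,B\ra=0$, we get
\[
\la e^{-i\theta}\mu(D)e^{i\theta}B,B\ra=\int_0^\ell\theta'\,|\mu'(D)^{1/2}B|^2dx+O\big(\|\lambda(D)B\|\,\|\lambda(D)\la D\ra^{-1}B\|\big).
\]
The right side is at least $c_s\|\lambda(D)B\|^2-C_s\|\lambda(D)\la D\ra^{-1}B\|^2$. Finally, $\|\tilde\Lambda^{1/2}A\|_s\le C_s\|\lambda(D)B\|$ and $\|\lambda(D)\la D\ra^{-1}B\|^2\le C_s\eps K_1\|B\|_{H^{s-1}}^2$.
\end{proof}

\begin{proposition}\label{prop.int}
For small $\eps$, the problem $\cL_0\phi=F$, $p=\tilde\Lambda A[g]+p_1$ has a unique solution, and
\begin{equation}\label{int}
N_s+\|\tilde\Lambda^{1/2}A\|_s+K_1^{-2/5}\|\Pi\Lambda A\|_{s+1}\le C_s\big(\|F\|_s+\|p_1\|_{s+1}\big).
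\end{equation}
\end{proposition}

\begin{proof}
By \eqref{Pr2}, we have $N_0\le C_s(\|F\|+\|p_1\|_1+\eps N_s)$. So \eqref{Pr1} and Lemma \ref{lem.sign} bound the first two terms in \eqref{int}, since $\eps K_1\to0$.

For the third term, apply Lemma \ref{lem.eq}(2) to $\pa_x^s\phi$ with $\delta=K_1^{-2/5}$. This gives
\[
\|\Pi p\|_{s+1}\le C_s(\delta^{-1}+K_1\delta^{3/2})(N_s+\|F\|_s)\le C_sK_1^{2/5}(N_s+\|F\|_s),
\]
and $\Pi\Lambda A=\Pi(p-p_1)$.

By density these estimates hold for $p\in H^{s+1}$ and $\|F\|_s<\infty$. For fixed $\eps$ and $F=0$, the map $p\mapsto g\mapsto\tilde\Lambda A[g]$ is bounded from $H^{s+1}$ to $H^{s+2}$, hence compact on $H^{s+1}$. Existence follows from the Fredholm alternative.
\end{proof}

\subsection{Return to the Navier--Stokes operator}

\begin{proposition}\label{prop.low}
Let $F$ have frequencies in $|k|\le2K_0$. There is $\phi$, linear in $F$, with $\phi=\phi_Y=0$ on $I\times\{0\}$ and
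\[
\|\rho(\cL^\eps\phi-F)\|_{L^2(Q)}\le C_s\eps^7\|F\|,\qquad \|\phi\|_{\mathcal X}\le C_s\eps^{-260}\|F\| .
\]
\end{proposition}

\begin{proof}
{\it Step 1: the ansatz.} Given $\tilde w$ with $\int Y\tilde w\,dY=0$, a function $A(x)$ and $\kappa\in\R$, put
\begin{equation}\label{ansatz}
w=\tilde w+AU'',\qquad \phi=\cG_\Lambda w+\kappa\,\eps^{-1}\chi(\eps Y)\psi^*(x,\eps Y).
\end{equation}
Then $\Delta\phi=w$ in $Q$, and $\phi=0$ on the wall. We have $\cG_0U''=U$ and $\int Yw\,dY=-A$. So \eqref{Green} gives
\[
\phi=AU+\cG_0\tilde w-(\Lambda A+\kappa p_0)Y+r,
\]
where, for every $j$,
\[
\|r(\cdot,Y)\|_j+\|r_Y(\cdot,Y)\|_j\le C_j\eps^2\la Y\ra^3\big(\|\tilde w\|_{j+2}+\|A\|_{j+2}+|\kappa|\big).
\]
Set
\[
T_2=-r_Y|_{Y=0},\qquad r_1=r+T_2Y,\qquad p=\Lambda A+\kappa p_0+T_2,\qquad \tilde\phi=\cG_0\tilde w-pY .
\]
Thus $\phi=AU+\tilde\phi+r_1$. Let $g$ be the slip of $\tilde\phi$. By \eqref{transp} and \eqref{Leps},
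\begin{equation}\label{red}
\cL^\eps\phi=\cL_0\tilde\phi-T_1\ \text{ in }Q,\qquad \phi_Y|_{Y=0}=\tau A+g,
\end{equation}
where
\begin{align*}
-T_1={}&A\big((c_1-c_1^0)U''+(c_2-c_2^0)U'''+(c_3-c_3^0)U'\big)\\
&-U''\pa_xr_1+c_3\pa_Yr_1-\eps^2w_{xx}+\eps c_4w_x+\eps c_5\phi_x .
\end{align*}
The $T_i$ are linear in $(\tilde w,A,\kappa)$. By \eqref{cdiff}, for every $j$,
\begin{equation}\label{T}
\|T_1\|_j+\|T_2\|_{j+1}\le C_j\big(\eps\|(\tilde w,A)\|_{j+1}+\eps^2\|(\tilde w,A)\|_{j+3}+\eps|\kappa|\big).
\end{equation}

\noindent{\it Step 2: a truncated system.} For given $F$ and $\kappa$ we solve, for $(\tilde w,p)$,
\begin{equation}\label{trunc}
\cL_0\tilde\phi=F+T_1(\Pi\tilde w,\Pi A,\kappa),\qquad p=\tilde\Lambda A+\kappa p_0+T_2(\Pi\tilde w,\Pi A,\kappa),\qquad A=A[g].
\end{equation}
The terms on the right of \eqref{T}, with $j=s$, satisfy
\begin{gather*}
\eps\|\Pi\tilde w\|_{s+1}+\eps^2\|\Pi\tilde w\|_{s+3}\le(\eps K_1+\eps^2K_1^3)N_s,\\
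\eps\|\Pi A\|_{s+1}\le(\eps K_1)^{1/2}\|\tilde\Lambda^{1/2}A\|_s,\qquad \eps^2\|\Pi A\|_{s+3}\le\eps K_1\|\Pi\Lambda A\|_{s+1}.
\end{gather*}
Each is at most $C\eps^{0.02}$ times the left side of \eqref{int}. So Proposition \ref{prop.int} and a Neumann series solve \eqref{trunc}, with $N_s\le C_s(\|F\|_s+|\kappa|)$.

Take $F=0$ and $\kappa=1$. As $\eps\to0$, we have $\|T_1\|_s\to0$ and $\|p-p_0\|_s\to0$. By \eqref{Pr2} and \eqref{cdiff}, $g(0)$ tends to the nonzero number of Corollary \ref{cor.Pr}(1). By linearity, for general $F$ we can therefore choose $\kappa$ so that $g(0)=0$, with $|\kappa|\le C_s\|F\|_s$. Then $\tau A+g=0$ on $I$.

\smallskip\noindent{\it Step 3: the truncation error.} Define $\phi$ by \eqref{ansatz}. The pressure of Step 1 exceeds that of \eqref{trunc} by
\[
\xi=(\Lambda-\tilde\Lambda)A+T_2\big((1-\Pi)\tilde w,(1-\Pi)A,0\big).
\]
So \eqref{red} gives $\phi_Y=-\xi$ on $I\times\{0\}$, and in $Q$
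\[
\cL^\eps\phi-F=-T_1\big((1-\Pi)\tilde w,(1-\Pi)A,0\big)-\cL_0(\xi Y).
\]
We add $\xi Ye^{-Y}$ to $\phi$, which restores the no-slip condition. By \eqref{T}, the total error is at most
\[
C_s\|(1-\Pi)(\tilde w,A)\|_6\le C_sK_1^{7-s}\|F\|_s\le C_sK_1^7(K_0/K_1)^s\|F\|\le C_s\eps^7\|F\| .
\]
The bound in $\mathcal X$ follows from $\|F\|_s\le C_s\eps^{-252}\|F\|$, the first equation in \eqref{trunc}, and $Y\le y_0/\eps$ in $Q$.
\end{proof}

\section{Analysis in high frequency}\label{sec.high}

Let $\cL_+$ be the operator of setting (H) with the coefficients of Section \ref{sec.lin}. It agrees with $\cL^\eps$ on functions with frequencies $k\ge K_0$.

\begin{proposition}\label{prop.high}
Let $\ell$, and then $\eps$, be small. If $\|F\|<\infty$, the equation $\cL_+\phi=F$ has a unique solution, and
\[
\|w\|+\|w_{YY}\|+\|\alpha w_Y\|+\|\alpha^2w\|\le C\eps^{-2}\|F\| .
\]
\end{proposition}

\begin{proof}
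Proposition \ref{prop.Gar} gives $\cD\le C_1(X+\|F\|)$. Apply Lemma \ref{lem.Ehr}(2) to each Fourier mode, with $U_0=U(0,\cdot)$ and $\eta=1/(8C_1)$. Replacing $U_0$ by $U$ in the result costs $C\ell X$, which is absorbed for small $\ell$. We obtain
\begin{equation}\label{H1}
X\le C\big(\|F\|+\|\Pi^R\cR\phi\|_-+\|Z\|\big),\qquad Z=\int_0^\infty e^{-\alpha Y}U'\phi\,dY .
\end{equation}
Since $m\ge K_0$, Lemma \ref{lem.eq}(1) gives $\|\Pi^R\cR\phi\|_-\le CK_0^{-1}E$. To bound $Z$, write $\cR\phi=(U\phi)_{YY}-2(U'\phi)_Y-U\alpha^2\phi$ and integrate by parts:
\[
P=-2\alpha Z+\int_0^\infty e^{-\alpha Y}[\alpha^2,U-1]\phi\,dY .
\]
By \eqref{basic} and the argument for \eqref{comm3}, the last term has norm at most $C\eps X$. Lemma \ref{lem.eq}(2) with $\delta=K_0^{-2/5}$ gives $\|P\|\le CK_0^{-3/5}E$. As $\alpha\ge\eps K_0$,
\[
\|Z\|\le C\big(\eps^{-1}K_0^{-8/5}+K_0^{-1}\big)E\le C\eps^{0.008}E .
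\]
So \eqref{H1} yields $N\le C\|F\|$.

Under the constraint $\int e^{-\alpha Y}w\,dY=0$ we have the elliptic estimate
\[
\|w_{YY}\|+\|\alpha w_Y\|+\|\alpha^2w\|\le C\big(\|\Delta_\alpha w\|+\|w\|\big).
\]
This is clear for the modes with $\alpha\le1$. For the others, $w$ differs from the solution of the Dirichlet problem by a multiple of $e^{-\alpha Y}$, and the constraint bounds this multiple. The equation gives $\|\Delta_\alpha w\|\le C(\eps^{-1}\|\alpha w\|+\|w_Y\|+\eps^{-1}\|F\|)$, and the stated estimate follows by interpolation.

The estimate is uniform along the family $tU+(1-t)U_0$, $tc_i$. At $t=0$ each Fourier mode gives a problem of index zero, as in Proposition \ref{prop.Pr}. The method of continuity concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lin}]
Extend $F$ by zero to one period, and then antiperiodically. Let $\Pi_+$ be the projection onto $k\ge K_0$. Solve $\cL_+\phi_+=\Pi_+F$ and consider
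\[
F_+:=\Pi_+F-\cL^\eps\Pi_+\phi_+=\cL_+(1-\Pi_+)\phi_+ .
\]
Every term of $\cL_+\phi_+$ has norm at most $C\eps^{-4}\|F\|$. The coefficients are smooth uniformly in $\eps$, so their Fourier coefficients beyond $K_0$ are $O(\eps^j)$ for every $j$. The first expression for $F_+$ then shows that its part with $k<0$ is $O(\eps)\|F\|$. The second shows the same for its part with $k>2K_0$.

Put $\phi_{hi}=2\Re\Pi_+\phi_+$. It satisfies the no-slip conditions, and
\[
F-\cL^\eps\phi_{hi}=F'+O(\eps)\|F\|,
\]
where $F'$ has frequencies in $|k|\le2K_0$ and $\|F'\|\le C_s\eps^{-4}\|F\|$. Apply Proposition \ref{prop.low} to $F'$ and add the two functions. We obtain a linear map $F\mapsto\phi$ with
\[
\|\phi\|_{\mathcal X}\le C\eps^{-300}\|\rho F\|_{L^2(Q)},\qquad \|\rho(\cL^\eps\phi-F)\|_{L^2(Q)}\le\tfrac12\|\rho F\|_{L^2(Q)} .
\]
A Neumann series gives an exact right inverse.
\end{proof}

\section{Nonlinear problem}\label{sec.nl}

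We now prove Theorem \ref{thm.main}. Fix $J=700$ and an interval $I$ on which Corollary \ref{cor.Pr} applies. Theorem \ref{thm.lin} will be used afterwards, on a smaller interval. For $d\in C^\infty(I)$, let $\mathcal Hd$ be the Poisson integral of a smooth compactly supported extension of $d$.

We construct $\Psi^a$ of the form \eqref{Psia}. Write $\Psi^P=Y+d_1(x)+\Phi_0$ with $\Phi_0\in\cS$. For $1\le j\le J$ we take
\[
\psi_j=\mathcal Hd_j+\kappa_j\psi^*,\qquad d_{j+1}=-\Phi_j|_{Y=0},
\]
and determine $(\kappa_j,\Phi_j)$ by induction. Expand $\Psi^a$ in powers of $\eps$ at fixed $Y$. The coefficient of $\eps^j$ is
\[
\varphi_j:=\Phi_j+d_{j+1}-\kappa_jp_0Y
\]
plus a polynomial in $Y$ that is known from the previous steps. Every term of $\cN(\Psi^a)$ contains $\Delta\Psi^a$ or one of its derivatives, and these involve only the $\Phi_i$. So the coefficient of $\eps^j$ in $\cN(\Psi^a)$ is $\cL_P\varphi_j-F_j$, with $F_j\in\cS$ already known. The no-slip conditions at order $j$ read
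\[
\varphi_j|_{Y=0}=0,\qquad \pa_Y\varphi_j|_{Y=0}=-\pa_y\mathcal Hd_j|_{y=0}.
\]
Corollary \ref{cor.Pr}(2) provides $\varphi_j$ and $\kappa_j$, hence $\Phi_j\in\cS$ and $d_{j+1}$. We close the expansion with
\[
\psi_{J+1}=\mathcal Hd_{J+1},\qquad \psi_{J+2}=0,\qquad \Phi_{J+1}=-Ye^{-Y}\pa_y\psi_{J+1}(x,0).
\]
Then $\Psi^a=\Psi^a_Y=0$ on the wall. By Taylor's formula, $|\cN(\Psi^a)|\le C\eps^{J+1}\la Y\ra^{-10}$ for $y\le y_0$.

Now $\cN(\Psi^a+\phi)=\cN(\Psi^a)+\cL^\eps\phi+\mathcal Q(\phi,\phi)$, where
\[
\mathcal Q(\phi,\varphi)=W^{-1}\big(\phi_Y(W\Delta\varphi)_x-\phi_x(W\Delta\varphi)_Y\big).
\]
The embedding $H^4(Q)\subset C^2(\overline Q)$ is uniform in $\eps$, so $\|\rho\,\mathcal Q(\phi,\varphi)\|_{L^2(Q)}\le C\|\phi\|_{\mathcal X}\|\varphi\|_{\mathcal X}$. Let $\mathcal P$ be the right inverse of Theorem \ref{thm.lin}. For small $\eps$, the map
\[
F\mapsto-\cN(\Psi^a)-\mathcal Q(\mathcal PF,\mathcal PF)
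\]
is a contraction of the ball $\|\rho F\|_{L^2(Q)}\le\eps^{700}$. Its fixed point gives a solution $\Psi=\Psi^a+\phi$ of \eqref{N}, with $\Psi=\Psi_Y=0$ on the wall and $\|\phi\|_{C^2(\overline Q)}\le C\eps^{400}$. It is smooth by elliptic regularity. Since
\[
\Psi_Y=U+O(\eps),\qquad \Psi_x=O(1),\qquad \Delta\Psi|_{Y=0}=\tau+O(\eps),
\]
the corresponding velocity satisfies \eqref{est.main}. The proof is complete. \qed

\section{Existence of regular separation points}\label{sec.ex}

We prove Theorem \ref{thm.ex}, using two forms of the Nash--Moser theorem from Part III of \cite{Ham}. The spaces are tame and the maps are smooth tame, in the sense of that paper.

\medskip\noindent
(NM1) (Theorem 1.1.3.) If the derivative of a map has a smooth tame family of right inverses, then near each point the map has a smooth tame right inverse.

\medskip\noindent
(NM2) (Theorem 3.3.1.) Let $\mathcal A(f_0,b_0)=0$. Suppose there are smooth tame maps $V$ and $\mathsf Q$, with $V$ linear in $F$ and $\mathsf Q$ bilinear in its last two arguments, such that
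\[
D_f\mathcal A(f,b)\,V(f,b)F=F+\mathsf Q(f,b)\{\mathcal A(f,b),F\}.
\]
Then for $b$ near $b_0$ the equation $\mathcal A(f,b)=0$ has a solution $f$ near $f_0$.

\medskip\noindent{\it Step 1: a formal solution.} Take $\beta=-2$. Equation \eqref{Pr}, with $\Psi=\Psi_Y=0$ and $\Psi_{YY}=-x$ on the wall, determines a formal power series in $Y$. By Borel's lemma it is the Taylor series of a smooth function. We glue this function to $Y$, in such a way that the profile $U_0=\Psi_Y(0,\cdot)=Y^2/2+\cdots$ is positive for $Y>0$. The residual in \eqref{Pr} is then flat at $Y=0$ and vanishes for $Y\ge1$.

Suppose that the residual is $x^nR_n(Y)+O(x^{n+1})$. We add to $\Psi$ the function
\[
-\frac{x^{n+1}}{n+1}\,U_0(Y)\int_0^Y\frac{R_n}{U_0^2}\,dY',
\]
which is smooth, flat at $Y=0$, and independent of $Y$ for $Y\ge1$. The new residual is $O(x^{n+1})$ and keeps the two properties above. A second use of Borel's lemma gives $\Psi^\circ$, satisfying the boundary conditions in \eqref{Pr} and \eqref{A1}--\eqref{A2}, such that $\cN_0(\Psi^\circ)$ is flat at $x=0$.

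\medskip\noindent{\it Step 2: a tame inverse.} Fix a small $\ell$. Let $\mathbb G=e^{-Y}H^\infty(I\times\R_+)$, and let $\mathbb F$ be the space of $\varphi$ with $\varphi_Y\in\mathbb G$ and $\varphi=\varphi_Y=0$ on the wall. The map
\[
\mathcal F:\mathbb F\times C^\infty(I)\to\mathbb G,\qquad \mathcal F(\varphi,\beta)=\cN_0(\Psi^\circ+\varphi),
\]
is smooth tame. Its derivative is $(\dot\varphi,\dot\beta)\mapsto\hat\cL\dot\varphi+\dot\beta UU'$. Here $U=(\Psi^\circ+\varphi)_Y$, and $\hat\cL$ is given by \eqref{LP} with $\Psi^\circ+\varphi$ in place of $\Psi^P$.

We periodize the coefficients as in Section \ref{sec.lin} for the part coming from $(\Psi^\circ,-2)$, and by a fixed tame extension operator in $x$ for the rest. For $(\varphi,\beta)$ near $(0,-2)$ they are admissible, with uniform constants. The data $F\in\mathbb G$ are extended antiperiodically in the same way. A direct computation gives
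\[
\hat\cL(pYU)=2p_xUU'+c_6\,p,\qquad c_6:=\hat\cL(YU).
\]
Let $(w,p)$ solve $\hat\cL\phi+c_6p=F$ in setting (P), and put
\begin{equation}\label{dot}
\dot\varphi=\phi+pYU,\qquad \dot\beta=-2p_x .
\end{equation}
Then $\hat\cL\dot\varphi+\dot\beta UU'=F$. Moreover $\dot\varphi=0$ and $\dot\varphi_Y=g$ on the wall, and $\dot\varphi\to0$ as $Y\to\infty$. Lemma \ref{lem.decay} applies to $\dot\varphi_{YY}$, with $\varrho=e^Y$ and $G=F+U''\dot\varphi_x-c_3\dot\varphi_Y-\dot\beta UU'$. It shows that $\dot\varphi\in\mathbb G$.

These solution operators, with either $g$ or $p$ prescribed, are tame. Indeed the constants in Lemma \ref{lem.Ehr}(1), Proposition \ref{prop.Gar} and Lemma \ref{lem.eq} depend only on $c_0,C_0,Y_0$. Higher derivatives of the coefficients enter Proposition \ref{prop.Pr} and Lemma \ref{lem.decay} only through commutators with $\pa_x^s$. We bound the coefficients in $L^\infty$ and interpolate. This adds only terms $C_s|(\varphi,\beta)|_{s+r}N_0$ to the right sides, where $|\cdot|_n$ denotes the gradings and $r$ is fixed. Normal derivatives are recovered from the equation in the same way. Hence
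\[
|(\dot\varphi,\dot\beta)|_n\le C_n\big(|F|_{n+r}+|(\varphi,\beta)|_{n+r}|F|_r\big)\qquad\text{when }g=0,
\]
and likewise when $p$ is prescribed. On antiperiodic functions these operators are inverses of smooth tame families. They are therefore smooth tame, by Theorem II.3.1.1 of \cite{Ham}.

\medskip\noindent{\it Step 3: an exact solution.} Taking $g=0$ in Step 2, we obtain right inverses of $D\mathcal F$, so (NM1) applies. Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. Since $\mathcal F(0,-2)$ is flat at $x=0$, the function $\zeta(x/\delta)\mathcal F(0,-2)$ is $O(\delta^2)$ in every norm. So, for small $\delta$, we can solve
\[
\mathcal F(\varphi,\beta)=\big(1-\zeta(x/\delta)\big)\mathcal F(0,-2),
\]
with $(\varphi,\beta+2)=O(\delta^2)$ in any fixed norm. Integrating from $Y=\infty$, we see that $\Psi^\circ+\varphi$ solves \eqref{Pr} for $|x|<\delta$. Its wall shear has a simple zero at distance $O(\delta^2)$ from the origin. After a translation, \eqref{A1}--\eqref{A2} hold, the positivity of $U(0,Y)$ near the wall being ensured by convexity.

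\medskip\noindent{\it Step 4: a flat wall.} It remains to make $\beta$ analytic. Denote the solution of Step 3 by $(\Psi^\circ,\beta^\circ)$, and repeat Step 2 around it with a smaller $\ell$. Now $\mathcal F(0,\beta^\circ)=0$. Let $p_*$ be the polynomial given by Corollary \ref{cor.Pr}(1) for the operator $\hat\cL+c_6p$ at this point. Put
\[
\mathcal A\big((\varphi,\kappa),b\big)=\mathcal F(\varphi,\,b-2\kappa p_*').
\]
For nearby arguments, $\tau$ has a single zero $x_0$ in $I$, which is simple and depends smoothly on $\varphi$. Given $F$, solve the problem of Step 2 with $p=\dot\kappa p_*$, choosing $\dot\kappa$ so that $g(x_0)=0$. The quotient
\[
A=-\frac g\tau=-\int_0^1g'\big(x_0+t(x-x_0)\big)dt\Big/\int_0^1\tau'\big(x_0+t(x-x_0)\big)dt
\]
is a smooth tame function of the data. With $\dot\varphi$ as in \eqref{dot}, we have $\dot\varphi+AU\in\mathbb F$. By \eqref{transp}, the derivative of $\mathcal A$ in the direction $(\dot\varphi+AU,\dot\kappa)$ equals $F+A\,\pa_Y\mathcal A$. This is the hypothesis of (NM2).

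Choose for $b$ a polynomial close to $\beta^\circ$ in $C^\infty(I)$. We obtain a solution of \eqref{Pr} with a regular separation point and with $\beta=b-2\kappa p_*'$, which is an entire function, real on the real axis. The map
\[
x+iy\ \longmapsto\ \int_0^{x+iy}\exp\Big(-\frac12\int_0^z\beta\Big)dz
\]
sends the real axis into itself and is conformal. Its local inverse is the complex potential of a flow along a flat wall with $\pa_x\log W(x,0)=\beta$. The proof is complete. \qed

\end{document}
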